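\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{tcolorbox}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\renewcommand{\epsilon}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\TSP}{\mathrm{TSP}}
\newcommand{\HK}{\mathrm{HK}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\Oe}{O_{\epsilon}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\drop}{\mathrm{drop}}
\newcommand{\tA}{\mathsf{A}}
\newcommand{\tB}{\mathsf{B}}
\newcommand{\tC}{\mathsf{C}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{claim}[lemma]{Claim}
\newtheorem{fact}[lemma]{Fact}

\title{Metric TSP in Sublinear Time: Reaching the Integrality Gap}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Azarmehr and Behnezhad recently showed that the value of metric TSP can be estimated within a factor $2-\delta$, for a small constant $\delta>0$, in truly subquadratic time.

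\smallskip
We bring the factor below $3/2$. For every $\epsilon>0$ there is a $\gamma>0$ such that the Held--Karp bound of any $n$-point metric can be estimated within $1+\epsilon$ in $O(n^{2-\gamma})$ time. Sublinear algorithms therefore come arbitrarily close to the integrality gap of the subtour LP, whatever its true value is. We also rule out a near-linear algorithm: every constant factor below $2$ requires $\Omega(n^{9/8})$ distance queries.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

The \emph{metric traveling salesperson problem} asks for the length $\TSP$ of a shortest Hamiltonian cycle in an $n$-point metric $(V,d)$. We consider algorithms that read the metric one distance at a time and output an estimate of this length. The input has $\Theta(n^2)$ entries, so a subquadratic algorithm sees a vanishing fraction of it.

Czumaj and Sohler~\cite{CS} estimate the weight of a minimum spanning tree (MST) within $1+\epsilon$ in $\Ot(n)$ time, which gives a factor of $2+\epsilon$ for TSP. Whether a factor below $2$ is possible was open until Azarmehr and Behnezhad~\cite{AB} obtained $2-\delta$ in $n^{2-\Omega(1)}$ time, for a small unspecified $\delta>0$. Their algorithm solves a gap problem for the \emph{Held--Karp bound}
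\begin{equation}\label{eq:hk}
\HK=\min\Big\{\sum_e d(e)x_e \ \Big|\ x(\delta(B))\ge 2\ \ (\emptyset\ne B\subsetneq V),\quad x\ge0\Big\},
\end{equation}
where $\delta(B)$ is the set of pairs with exactly one end in $B$. This is twice the value of their Cut LP, and it lies between one and two times the MST weight. They tell the two ends of this range apart.

\paragraph{Our result.}
We estimate the Held--Karp bound to any constant accuracy.

\begin{tcolorbox}
\begin{theorem}[Main result]\label{thm:main}
For every $\epsilon>0$ there are a constant $\gamma>0$ and a randomized algorithm that uses $O(n^{2-\gamma})$ time and distance queries on any $n$-point metric and, with probability at least $2/3$, outputs $\widehat{\HK}$ with
\[
\HK\le\widehat{\HK}\le(1+\epsilon)\HK .
\]
In particular, for an absolute constant $\gamma>0$, one can compute in $O(n^{2-\gamma})$ time an estimate that satisfies, with probability at least $2/3$,
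\[
\TSP\le\widehat{\TSP}\le\big(\tfrac32-10^{-37}\big)\TSP .
\]
\end{theorem}
\end{tcolorbox}

The second statement follows from the first. If $\TSP\le\alpha\HK$ holds on a class of metrics, then $\alpha\widehat{\HK}$ estimates $\TSP$ within $\alpha(1+\epsilon)$ on that class. Wolsey~\cite{Wol} proved this inequality for all metrics with $\alpha=3/2$, and Karlin, Klein, and Oveis Gharan~\cite{KKO} with $\alpha=3/2-10^{-36}$. If the four-thirds conjecture holds, the same algorithm achieves $4/3+\epsilon$.

\paragraph{Prior progress on special metrics.}
Chen, Kannan, and Khanna~\cite{CKK} beat the factor $2$ for graphic metrics and studied $(1,2)$-metrics. Chen, Khanna, and Tan~\cite{CKT} beat it with $\Ot(n^{3/2})$ queries when an MST is supplied or has unit weights. The table compares the best truly subquadratic bounds known to us with what Theorem~\ref{thm:main} gives. Our factor for general metrics is smaller than the earlier factor for graphic ones.

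\begin{center}
\begin{tabular}{llll}
\hline
Metrics & Earlier factor & This paper & Integrality gap bound\\
\hline
general & $2-\delta$ \cite{AB} & $3/2-10^{-37}$ & \cite{KKO}\\
graphic & $1.67$ \cite{BRRS} & $7/5+\epsilon$ & \cite{SV}\\
$(1,2)$ & $1.414$ \cite{AN} & $5/4+\epsilon$ & \cite{QSWZ}\\
\hline
\end{tabular}
\end{center}

Estimation of the Held--Karp bound has also been studied in the semi-streaming model~\cite{Ali}.

\paragraph{Lower bounds.}
For TSP itself, some factor larger than $1$ requires $\Omega(n^2)$ queries~\cite{CKK}. At the other end, $\Ot(n)$ queries beat the factor $2$ on graphic and $(1,2)$-metrics~\cite{CKK,BRRS}, and one might hope for the same on all metrics. We show that this is impossible.

\begin{theorem}\label{thm:lower}
For every constant $\delta>0$, a randomized algorithm that estimates $\TSP$ within a factor $2-\delta$ on all metrics, with probability at least $2/3$, makes $\Omega(n^{9/8})$ queries.
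\end{theorem}

A short reduction from the matching lower bound of Azarmehr, Behnezhad, Roghani, and Rubinstein~\cite{ABRR} shows that $\gamma$ must vanish with $\epsilon$ in Theorem~\ref{thm:main}.

\begin{theorem}\label{thm:hk-lower}
For every $\gamma>0$ there is an $\epsilon>0$ such that estimating $\HK$ within $1+\epsilon$ requires $\Omega(n^{2-\gamma})$ queries, even on $(1,2)$-metrics.
\end{theorem}

\paragraph{What remains open.}
Our exponent is tiny: the proof gives $\gamma=2^{-2^{O(\epsilon^{-4})}}$. We do not determine the exponent needed to beat the factor $2$, which now lies in $[9/8,2)$. For metric Steiner tree the corresponding exponent is $3/2$~\cite{MRTV}. We also do not prove that the integrality gap is the best possible factor, although a substantial improvement on $3/2$ would be new even for polynomial-time algorithms that read the whole metric.

\section{Technical Overview}

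We split the LP into pieces whose values add up to $\HK$ with a small error. Each piece can be solved by a constant number of matching computations.

\paragraph{Rooting the metric.}
We sample about $n/\Delta$ points, where $\Delta$ is a small power of $n$. Points far from the sample have sparse neighborhoods, so their part of the LP can be written down and solved. For the other points we contract the sample to a root. The ball around a point that reaches up to the root then has at most $\Delta$ points, and we can afford any polynomial-time computation inside it. Rooting at a random sample and treating sparsely populated regions explicitly are ideas from~\cite{AB}.

\paragraph{Separating the scales.}
The rooted instance still has $\Theta(\log n)$ distance scales, and the matching stage can handle only constantly many at once. We move up through the scales and remove crowded regions as separate instances, in the spirit of Bartal, Gottlieb, and Krauthgamer~\cite{BGK}. The danger is an error of $\epsilon\HK$ at every scale. Two devices prevent this. First, we charge the net points of a crowded region to the decrease, over nearby scales, in the length of the shortest network that passes close to all points. These decreases telescope, much as in the analyst's traveling salesman theorem~\cite{Jon}. Second, the radius of a removed region is exponentially distributed, so an edge is far more likely to be removed than to be cut.

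\paragraph{Cells and forests.}
Each removed instance is divided into cells with a constant number of ports, as in Arora's scheme~\cite{Aro}. The inside of a cell is summarized by a convex function of constantly many variables. The LP becomes a convex program over the forest polytope of the ports, in line with the spanning-tree view of Held and Karp~\cite{HK}. We solve it by a constant number of Frank--Wolfe steps~\cite{FW}. Each step needs a forest of small degree and nearly maximum weight, which a Kruskal-type procedure builds from constant-factor matchings. These matchings are represented by oracles, and each oracle calls the earlier ones. This way of composing oracles is due to Bhattacharya, Kiss, and Saranurak~\cite{BKS}. We need a version whose approximation factor stays constant when only a polynomially small fraction of the vertices is relevant, and we prove one by sample-based peeling~\cite{PR,KMNT}.

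\paragraph{The lower bound.}
We must make it hard to tell whether a set of costly points has a large matching. The matching edges are hidden among edges to dummy vertices, as in~\cite{PR}. Clusters of nearly zero diameter, used as camouflage for Steiner tree in~\cite{CKTS}, equalize all degrees at almost no cost to the tour. An algorithm then learns about a vertex only by finding two points of the same group, and this takes many queries.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Notation.}
We fix $\epsilon\le1/10$ and let $n$ be large. The constants in $O(\cdot)$ are absolute in Sections~\ref{sec:prelim}--\ref{sec:impl}. Those in $\Oe(\cdot)$, $\Ot(\cdot)$ and $o(\cdot)$ may depend on $\epsilon$, and $\Ot$ also hides logarithmic factors. We write $M$ for the MST weight of the input and $\mu(H)$ for the maximum matching size of a graph $H$. Ties are broken by a fixed order.

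The closed ball of radius $r$ is $B(v,r)$. A set is \emph{$r$-separated} if its pairwise distances exceed $r$; such a set has at most $1+2M/r$ points. An \emph{$r$-net} is a maximal $r$-separated set. For a vector $x$ on pairs, $d\cdot x$ is its cost, $\deg_x(v)$ is the weight at $v$, and $x[B]$ is the weight inside $B$. The \emph{forest polytope} consists of the $y\ge0$ with $y[B]\le|B|-1$ for all nonempty $B$. It contains every forest.

We allow distinct points at distance zero in auxiliary instances. A vector $x\ge0$ on the pairs of $X$ is \emph{feasible for $X$} if every cut of $X$ has weight at least $2$, and $\HK(X)$ is the least cost of such a vector. It is standard that $M\le\HK\le\TSP\le2M$, and that some optimal solution has all degrees equal to $2$ when $|X|\ge2$~\cite{GB}.

\paragraph{Tools.}
We use three further known results.

\begin{fact}[Splitting off, \cite{Lov}]\label{fact:split}
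Let $x\ge0$ be a rational vector on the pairs of $Y$, and let $X\subseteq Y$. Suppose every cut that separates two points of $X$ has weight at least $2$. Then $x$ contains a fractional packing of paths, with ends in $X$ and interiors outside $X$, such that replacing each path by the pair of its ends gives a feasible vector for $X$. In particular, $\HK(X)\le\HK(Y)$.
\end{fact}

This is Lov\'asz's theorem that a vertex of an Eulerian multigraph can be split off completely while preserving all other pairwise edge-connectivities, applied to a multiple of $x$.

\begin{fact}[\cite{CQ}]\label{fact:cq}
The Held--Karp bound of the shortest-path metric of a connected weighted graph with $m$ edges can be approximated within $1+\epsilon$ in $\Ot(m)$ time, with high probability.
\end{fact}

\begin{fact}[\cite{Gha}]\label{fact:mis}
In an $n$-vertex graph of maximum degree $k$, membership in a single maximal independent set, determined by the random bits, can be decided for any vertex with $\mathrm{poly}(k\log n)$ adjacency-list probes, with high probability. The same holds for a maximal matching.
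\end{fact}

The algorithm of Fact~\ref{fact:mis} directly simulates a simple distributed process, and its running time obeys a bound of the same form.

\paragraph{Normalization.}
We compute $\widehat M\in[M,2M]$ in $\Ot(n)$ time~\cite{CS} and round all distances up to multiples of $\epsilon\widehat M/n$. This preserves the triangle inequality and raises $\HK$ by at most $2\epsilon M$. After rescaling, distinct points have positive integer distances and
\[
n-1\le M=\Oe(n).
\]
It now suffices to estimate $\HK$ with additive error $O(\epsilon M)$. Shifting the estimate and rescaling $\epsilon$ then gives Theorem~\ref{thm:main}.

\paragraph{Local access.}
Let $\Delta=n^a$, for a constant $a\le1/4$ fixed in Section~\ref{sec:impl}. A function is \emph{$c$-local} if, after preprocessing, it can be evaluated on any argument in $\Ot(n\Delta^c)$ time. Random choices are drawn when first needed and then stored. Our functions have polynomially many arguments, so high-probability guarantees hold for all arguments at once. The continuous random parameters below can be sampled to $O(\log n)$ bits, which changes the outcome with probability $o(1)$.

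\section{The Rooted Instance}\label{sec:root}

For a nonempty set $H\subseteq V$, add a \emph{root} $o$ and define
\[
d_H(u,o)=d(u,H),\qquad d_H(u,v)=\min\{d(u,v),\ d(u,H)+d(v,H)\}.
\]
This is the metric with $H$ contracted. Let $\HK(X\mid H)$ be the Held--Karp bound of $X\cup\{o\}$ under $d_H$.

\subsection{Removing a Region}

The next lemma describes the cost of treating a set $X$ as a separate rooted instance.

\begin{lemma}\label{lem:remove}
Let $X\subseteq Y\subseteq V$, and suppose $d(u,H)\le\ell$ for all $u\in X$. Let $\phi$ map each point of $X$ to its nearest point of $H$ and fix the points of $Y\setminus X$.
\begin{enumerate}
\item $\HK(Y)\le\HK(\phi(Y))+\HK(X\mid H)$.
\item Call a pair \emph{inner} if both ends are in $X$ and its length is at most $\ell$. The \emph{toll} of any other pair is the sum of $d(u,H)$ over its ends $u\in X$. Given $x$ feasible for $Y$, let $I$ be its cost on inner pairs and $\tau$ its weighted sum of tolls. Then
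\[
\HK(X\mid H)\le I+\tau+2\ell|\phi(X)|,
\]
and there is an $x'$ feasible for $\phi(Y)$ with
\[
d\cdot x'\le d\cdot x-I+\tau+6\ell|\phi(X)| .
\]
The vector $x'$ consists of the images under $\phi$ of the non-inner edges of $x$, and of new edges of length at most $3\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
For the first part, take an optimal rooted solution. Replace each edge $uo$ by $u\phi(u)$, and each edge $uv$ with $d_H(u,v)<d(u,v)$ by the two edges $u\phi(u)$ and $v\phi(v)$. The cost is unchanged. Add an optimal solution for $\phi(Y)$. A cut of $Y\cup\phi(Y)$ either separates $\phi(Y)$ or has one side inside $X\setminus\phi(Y)$, and in both cases its weight is at least $2$. Now apply Fact~\ref{fact:split}.

For the second part, assume $X\neq\emptyset$. Keep the inner edges of $x$, and replace every other edge by a root edge at each of its ends in $X$. Every nonempty $B\subseteq X$ other than $Y$ retains a cut of weight at least $2$. One more root edge of weight $2$ handles the case $B=Y$. This proves the first inequality.

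The image of $x$ under $\phi$ is feasible for $\phi(Y)$. The image of a non-inner edge is longer than the edge by at most its toll. The image of an inner edge joins two points of $\phi(X)$ at distance at most $3\ell$. Discard these latter images, and add weight $2$ on a maximal forest of the graph of all such pairs. Any cut crossed by a discarded edge is crossed by the forest, so the result is feasible.
\end{proof}

\subsection{Contracting a Sample}

Form $S$ by sampling each point with probability $10\ln n/\Delta$, query all distances from $S$, and let $h(v)=d(v,S)$. With high probability $|S|=\Ot(n/\Delta)$, and for every $v$ at most $\Delta$ points are at distance less than $h(v)$ from $v$. We condition on this. Choose $R$ so that $\ln(R/\sqrt\Delta)$ is uniform in $[0,1/\epsilon]$, and let
\[
X=\{v:h(v)\le R\},\qquad Y=(V\setminus X)\cup S.
\]

\begin{lemma}\label{lem:root}
The quantity $\HK(Y)+\HK(X\mid S)-\HK(V)$ is nonnegative and has expectation $O(\epsilon M)$. Moreover, $\HK(Y)$ can be approximated within $1+O(\epsilon)$ in $\Ot(n^2/\sqrt\Delta)$ time.
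\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:remove} to an optimal solution for $V$, with $H=S$ and $\ell=R/\epsilon$. The quantity lies between $0$ and $2\tau+8\ell|S|$, and $\ell|S|=o(M)$. A non-inner edge with both ends in $X$ has toll at most $2R$, which is at most $2\epsilon$ times its length. An edge $uv$ with $0<h(u)\le h(v)$ has exactly one end in $X$ with probability at most $\epsilon\ln(h(v)/h(u))\le\epsilon d(u,v)/h(u)$, and its toll is then $h(u)$. Hence $\E[\tau]\le3\epsilon\HK(V)$.

To approximate $\HK(Y)$, greedily compute an $(\epsilon\sqrt\Delta/4)$-net $N$ of $Y$, querying all distances from its $\Oe(n/\sqrt\Delta)$ points. Let $\nu(u)$ be the net point nearest to $u$. Form a graph on $Y$ from all pairs that meet $N\cup S$, and all pairs $uv$ with $u\notin S$ and $d(\nu(u),v)\le\sqrt\Delta/2$. A pair of the second kind has $d(u,v)<\sqrt\Delta<h(u)$, so there are at most $\Delta$ of them for each $u$. Any omitted pair has $d(u,v)\ge\sqrt\Delta/4$, so the path through $\nu(u)$ has length at most $(1+2\epsilon)d(u,v)$. The graph has $\Ot(n^2/\sqrt\Delta)$ edges, and Fact~\ref{fact:cq} applies.
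\end{proof}

It remains to estimate $\HK(X\mid S)$. The points of $S$ are at distance zero from the root and can be dropped. \emph{From now until Section~\ref{sec:lower}, $(V,d)$ denotes this rooted instance} and $\rho\in V$ its root, while $n$ and $M$ keep their values. It has the following properties.
\begin{enumerate}
\item Distances are positive integers, available in constant time. The MST has weight at most $2M$, and $h(v)=d(v,\rho)=\Oe(\sqrt\Delta)$.
\item The \emph{home ball} $\{u:d(u,v)<h(v)\}$ of every point $v$ has at most $\Delta$ points.
\end{enumerate}

\section{Level Decomposition}\label{sec:levels}

Let $L=\lceil\epsilon^{-2}\rceil$ and $\Lambda=60L$. Choose $\theta$ uniformly from $\{0,\dots,L^2-1\}$ and put
\[
r_j=2^{\theta+(j-1)L^2},\qquad \ell_j=Lr_j\qquad(j\ge0).
\]
Let $J\ge1$ be the first index with $r_J\ge\max_v h(v)$, so $r_J=\Oe(\sqrt\Delta)$. For each $0\le j\le J$, fix an $r_j$-net $N_j$ that contains $\rho$, and let $\pi_j(v)$ be the point of $N_j$ nearest to $v$. Note that $N_0=V$ and $N_J=\{\rho\}$.

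A point $v$ is \emph{heavy} at level $j$ if $h(v)\le\ell_j$ or $|N_j\cap B(v,\ell_j)|>\Lambda$. Otherwise it is \emph{light}. Let $g_j(v)$ be the distance from $v$ to the nearest heavy point. Draw independent exponential variables $t_j$ of mean $1$, and define
\[
U_j=\{v\in V:g_j(v)\le t_j\ell_j\},\qquad P_j=\{p\in N_j:g_j(p)\le t_j\ell_j+r_j\}.
\]
Thus $\pi_j(U_j)\subseteq P_j$. Starting from $V_0=V$, level $j$ replaces the points of $U_j$ by $P_j$:
\[
X_j=V_j\cap U_j,\qquad V_{j+1}=(V_j\setminus U_j)\cup P_j,\qquad \HK_j=\HK(X_j\mid N_j).
\]
We have $\HK_0=0$ and $V_{J+1}=\{\rho\}$. This section proves the following.

\begin{lemma}\label{lem:levels}
The quantity $\sum_j\HK_j-\HK(V)$ is nonnegative and has expectation $O(\epsilon M)$.
\end{lemma}

\subsection{A Packing Bound}

Embed $V$ isometrically in $\ell_\infty^V$. A \emph{network} is a finite connected graph, whose edges are intervals, together with a $1$-Lipschitz map into this space. Let $f(r)$ be the infimum of the lengths of networks whose image comes within $r$ of every point of $V$. The function $f$ is nonincreasing, and $0\le f\le2M$.

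\begin{lemma}\label{lem:packing}
Let $0<r\le R$. If $P\subseteq V$ is $r$-separated and lies within distance $R$ of a set $C\subseteq V$, then
\[
r|P|\le12\big(f(r/4)-f(9R)\big)+48R|C|.
\]
\end{lemma}

\begin{proof}
We may assume $|P|\ge2$. Take a network $T$ that comes within $r/4$ of every point. By detaching one end of some edges we may assume that $T$ is a tree, and we root it anywhere. Write $|T|$ for its length. \emph{Mark} the points of $T$ whose image is within $2R$ of $C$. For each $p\in P$, pick a point of $T$ whose image is within $r/4$ of $p$. These points are more than $r/2$ apart in $T$, so the balls of radius $r/4$ around them in $T$ are disjoint and marked. The marked length is therefore at least $r|P|/4$.

Let $T'$ consist of the root and all points that have a descendant at distance at least $4R$, and let $g=|T|-|T'|$. Every point of $T$ is within $4R$ of $T'$. If $T'$ has $k$ leaves other than the root, then $4Rk\le g$, and $T'$ is the union of at most $2k$ vertical paths without interior branch points.

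Scan each of these paths from the bottom. At the next marked point, select the segment of length $4R$ above it and continue from the top of that segment. Stop when there is no room for a segment. If $m$ segments are selected in total, the marked length in $T'$ is at most $4Rm+8Rk$. Hence
\begin{equation}\label{eq:marked}
r|P|/4\le 3g+4Rm\le3(g+2Rm).
\end{equation}

Delete the interiors of the selected segments from $T'$. Every component other than that of the root has a marked top point. Join each of these $m$ points to $C$ by an edge of length at most $2R$. At most $|C|+1$ components remain, so restoring at most $|C|$ segments makes the graph connected. The new network comes within $r/4+8R\le9R$ of every point. Therefore
\[
f(9R)\le|T|-g-4Rm+2Rm+4R|C|.
\]
Substitute this bound on $g+2Rm$ into \eqref{eq:marked}, and let $|T|$ tend to $f(r/4)$.
\end{proof}

\begin{claim}\label{clm:portals}
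$\E\big[\sum_j\ell_j|P_j|\big]=O(\epsilon M)$.
\end{claim}

\begin{proof}
Define $\drop_j(t)=f(r_j/4)-f(9(t+3)\ell_j)$ for $t\ge0$. Let $C$ be a maximal $2\ell_j$-separated set of points $v$ with $|N_j\cap B(v,\ell_j)|>\Lambda$. Their balls of radius $\ell_j$ are disjoint. Lemma~\ref{lem:packing}, applied to the net points in these balls, gives
\[
60\ell_j|C|=\Lambda r_j|C|\le12\,\drop_j(0)+48\ell_j|C|.
\]
Thus $\ell_j|C|\le\drop_j(0)\le\drop_j(t_j)$. All of $P_j$ is within $(t_j+3)\ell_j$ of $C\cup\{\rho\}$, so a second application gives
\[
\ell_j|P_j|\le60L(t_j+3)\big(\drop_j(t_j)+\ell_j\big).
\]
Each power of two occurs among the $r_j$ with probability at most $1/L^2$. For fixed $t$, telescoping therefore yields
\[
\E_\theta\sum_j\drop_j(t)\le\frac1{L^2}\sum_{i\in\mathbb Z}\Big(f(2^i/4)-f(9(t+3)L2^i)\Big)\le\frac{2M\lceil\log_2(36(t+3)L)\rceil}{L^2}.
\]
Averaging over the exponential distribution bounds the expectation in the claim by $O(M\log L/L)+\Oe(\sqrt\Delta)=O(\epsilon M)$.
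\end{proof}

\subsection{Adding Up the Levels}

\begin{proof}[Proof of Lemma~\ref{lem:levels}]
We apply Lemma~\ref{lem:remove} with $(X,Y,H,\ell)=(X_j,V_j,N_j,\ell_j)$, and call its map $\phi_j$. Since $\phi_j(V_j)\subseteq V_{j+1}$, the first part gives $\HK(V_j)\le\HK(V_{j+1})+\HK_j$. This proves nonnegativity.

For the upper bound, start with an optimal solution $x^0$ for $V$. Given $x^j$ feasible for $V_j$, let $I_j$, $\tau_j$ and $x'$ be as in the second part. The maps $\phi_i$ with $i<j$ move any point by a total of at most $r_j$. So every point of $V$ is within $2r_j$ of $\phi_j(V_j)$. Attach each point of $P_j\setminus\phi_j(V_j)$ to $x'$ by an edge of weight $2$ and length at most $2r_j$. The result $x^{j+1}$ is feasible for $V_{j+1}$, and
\[
d\cdot x^{j+1}\le d\cdot x^j-I_j+\tau_j+10\ell_j|P_j|.
\]
Write $I=\sum_jI_j$, $\tau=\sum_j\tau_j$ and $Z=\sum_j\ell_j|P_j|$. Summing over the levels gives
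\begin{equation}\label{eq:sum}
I\le\HK(V)+\tau+10Z,\qquad \sum_j\HK_j\le I+\tau+2Z.
\end{equation}
We bound the tolls of long and short edges separately.

\emph{Edges longer than $\ell_j$.} An edge created at an earlier level has length at most $3\ell_{j-1}+2r_j\le\ell_j$ at level $j$. So a long edge of $x^j$ is the image of an edge $e$ of $x^0$ with $d(e)\ge\ell_j-2r_j\ge\ell_j/2$. Its toll is at most $2r_j$. The sum of $2r_j$ over all $j$ with $\ell_j\le2d(e)$ is at most $8d(e)/L$. Long edges therefore contribute at most $8\HK(V)/L$ to $\tau$.

\emph{Edges of length at most $\ell_j$.} Condition on $\theta$, the nets and $t_0,\dots,t_{j-1}$, which fixes $x^j$. Consider such an edge $uv$ with $g_j(u)\le g_j(v)$. It pays a toll, of at most $r_j$, only if exactly one end is in $U_j$. Since $g_j$ is $1$-Lipschitz, this has probability
\[
e^{-g_j(u)/\ell_j}-e^{-g_j(v)/\ell_j}\le\frac{2d(u,v)}{\ell_j}\,e^{-g_j(v)/\ell_j}=\frac{2d(u,v)}{\ell_j}\Pr[uv\text{ is inner}].
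\]
The expected contribution of short edges to $\tau_j$ is thus at most $2\E[I_j]/L$.

Together, $\E[\tau]\le(8\HK(V)+2\E[I])/L$. By \eqref{eq:sum} and Claim~\ref{clm:portals}, $\E[I]=O(M)$. Hence $\E[\tau]=O(\epsilon M)$, and \eqref{eq:sum} completes the proof.
\end{proof}

\section{Cell Decomposition and Local Solutions}\label{sec:cells}

Fix a level $j\ge1$. We write $d_j$ for the contracted metric $d_{N_j}$, $o$ for its root, and $h_j(v)=d(v,N_j)\le r_j$.

\subsection{Cells and Ports}

Cells are defined at the scale of the previous level. In this subsection, heavy and light refer to level $j-1$, and $r=r_{j-1}$, $\ell=\ell_{j-1}$.

A heavy point of $X_j$ lies in $U_{j-1}\cap V_j$, and hence in $P_{j-1}$. It forms a \emph{cell} by itself and is the \emph{port} of that cell. The light points are partitioned by the method of Calinescu, Karloff, and Rabani~\cite{CKR}. Choose a uniform $\beta\in[\ell/8,\ell/4]$ and a uniformly random order of $N_{j-1}$. The \emph{center} of a light point is the first net point within distance $\beta$ of it. The light points of $X_j$ with the same center form a cell. Within each cell, group the points by their value of $\pi_{j-1}$, and make the first point of each group a port. Let $Q_j$ be the set of all ports.

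Every point is within $2r$ of a port of its cell. A cell of light points has diameter at most $\ell/2$, so it lies in the home ball of each of its points $v$. The corresponding values of $\pi_{j-1}$ lie in $B(v,\ell)$. Thus \emph{every cell has at most $\Delta$ points and at most $\Lambda$ ports.}

A pair is \emph{allowed} if it joins two ports or lies in $A\cup\{o\}$ for a cell $A$. Let $\HK_j'\ge\HK_j$ be the least $d_j$-cost of a feasible vector for $X_j\cup\{o\}$ that uses only allowed pairs.

\begin{lemma}\label{lem:cells}
$\E\big[\sum_{j\ge1}(\HK'_j-\HK_j)\big]=O(\epsilon M)$ and $\E\big[\sum_{j\ge1}r_j|Q_j|\big]=O(\Lambda2^{L^2}M)$.
\end{lemma}

\begin{proof}
Take an optimal solution for $\HK_j$ with degree $2$ at every point of $X_j$. Replace each edge $uv$ with $d_j(u,v)<d(u,v)$ by two root edges, which preserves feasibility, cost and these degrees. Then reroute each edge between different cells through ports within $2r$ of its ends. This costs at most $8r$ per unit of weight. The edges at heavy points have total weight at most $2|P_{j-1}|$, so they contribute at most $16r|P_{j-1}|$.

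Consider an edge $uv$ between light points. If $d(u,v)>\ell/4$, its rerouting cost is at most $32d(u,v)/L$. Otherwise, all possible centers of $u$ and $v$ lie in $B(u,\ell)$, so there are at most $\Lambda$ of them. Sort them by their distance to the set $\{u,v\}$. Suppose the $i$-th is the first in the random order to come within $\beta$ of this set, and that it separates $u$ from $v$. Then $\beta$ lies between its distances to $u$ and $v$, and it precedes the $i-1$ closer centers. This has probability at most $8d(u,v)/(i\ell)$. The expected rerouting cost is therefore $O(\log\Lambda/L)\,d(u,v)=O(\epsilon)\,d(u,v)$. The first bound follows from Lemma~\ref{lem:levels} and Claim~\ref{clm:portals}.

Fix $p\in\pi_{j-1}(X_j)$. The centers of all light points mapped to $p$ are within $\ell/4+2r\le\ell$ of any one of these points, so there are at most $\Lambda$ such centers. Hence $|Q_j|\le(\Lambda+1)|\pi_{j-1}(X_j)|$. The set $\pi_{j-1}(X_j)$ lies within $2r_j$ of $P_j$, and $18r_j\le r_{j+1}/4$. Lemma~\ref{lem:packing} gives
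\[
r_{j-1}|\pi_{j-1}(X_j)|\le12\big(f(r_{j-1}/4)-f(r_{j+1}/4)\big)+96r_j|P_j|.
\]
The right side sums to $O(M)$ in expectation, and $r_j=2^{L^2}r_{j-1}$.
\end{proof}

\subsection{A Convex Program on the Ports}\label{sec:convex}

Create $2\Lambda$ copies of each port, at distance zero from it, and call them \emph{terminals}. Let $W$ be the set of terminals, $W_A$ the set of those of a cell $A$, and $A^+=A\cup W_A$. A pair of terminals is \emph{crossing} if its ends belong to different cells.

For a vector $z\ge0$ on the pairs of $W_A\cup\{o\}$, let $c_A(z)$ be the least $d_j$-cost of a vector $x\ge0$ on the pairs of $A^+\cup\{o\}$ such that, for every nonempty $B\subseteq A^+$,
\begin{equation}\label{eq:cell}
x(\delta(B))\ge
\begin{cases}
z(\delta(B\cap W_A))&\text{if }B\cap W_A\ne\emptyset,\\
2&\text{otherwise.}
\end{cases}
\end{equation}
Such a local solution supplies the connectivity $z$ and also serves all points of the cell. The function $c_A$ is convex and nondecreasing. Raising $z_e$ by $t$ raises it by at most $t\,d_j(e)$, and $c_A(0)\le2r_j|A|$.

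For $y\ge0$ on the pairs of $W\cup\{o\}$, let $y_A$ be its restriction to $W_A\cup\{o\}$ and put
\[
\Phi(y)=\sum_{e\text{ crossing}}d_j(e)y_e+\sum_Ac_A(y_A).
\]
Then $\Phi(y+y')\le\Phi(y)+d_j\cdot y'$ for $y'\ge0$. For $y\ge0$ on the pairs of $W$ alone, let $\bar y$ be obtained by adding a root edge of weight $\max\{0,2-\deg_y(w)\}$ at each terminal $w$. Define the convex function $\Psi(y)=\Phi(\bar y)$.

\begin{lemma}\label{lem:convex}
Every $y$ in the forest polytope of $W$ satisfies $\Psi(y)\ge\HK_j$. Some $y^*$ in this polytope has all degrees at most $2$ and satisfies $\Psi(y^*)\le\HK'_j$.
\end{lemma}

\begin{proof}
For nonempty $B\subseteq W$ we have $\bar y(\delta(B))\ge2|B|-2y[B]\ge2$. Add the crossing edges of $y$ to optimal local solutions for the $\bar y_A$. By \eqref{eq:cell}, the sum is feasible for $X_j\cup W\cup\{o\}$. Its cost is $\Psi(y)$, which proves the first statement.

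For the second, take a rational optimal solution $x$ for $\HK'_j$. Let $x_A$ be its restriction to $A\cup\{o\}$, and let $x^{\rm cr}$ be its part between different cells. Apply Fact~\ref{fact:split} to the set $Q_j\cup\{o\}$. A path of the packing that has interior points stays within one set $A\cup\{o\}$. We thus obtain vectors $z_A$, on the ports of $A$ and the root, such that $z_A$ is routed in $x_A$ and $x^{\rm cr}+\sum_Az_A$ is feasible for $Q_j\cup\{o\}$. Cap the entries of each $z_A$ at $2$. This preserves feasibility, and every port now has degree at most $2\Lambda$ in $\sum_Az_A$.

Spread the ends of these edges evenly from each port to its copies, and call the result $z'$. Every terminal has $\deg_{z'}(w)\le1$. The vector $x_A$, together with large weights on the zero-length pairs between ports and their copies, satisfies \eqref{eq:cell} for $z'_A$. Hence $\Phi(z')\le\sum_Ad_j\cdot x_A$.

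Link each terminal $w$ to its port with weight $2-\deg_{z'}(w)\ge\deg_{z'}(w)$. We claim that these links, $z'$ and $x^{\rm cr}$ together are feasible for $Q_j\cup W\cup\{o\}$. Moving a terminal to the side of its port never increases a cut. If a set $B\not\ni o$ contains a port, such moves reduce its cut to a cut of $x^{\rm cr}+\sum_Az_A$. If $B$ contains only terminals, they reduce it to the cut around one terminal, which has weight $2$. This proves the claim.

Apply Fact~\ref{fact:split} once more, to the set $W\cup\{o\}$. We obtain a feasible $y\le z'+y'$, where $y'$ is routed in $x^{\rm cr}$ and the links. Therefore
\[
\Phi(y)\le\Phi(z')+d_j\cdot x^{\rm cr}\le\HK'_j.
\]
Each terminal has degree at most $2$ in $y$, and hence exactly $2$. So $y[B]=|B|-y(\delta(B))/2\le|B|-1$ for all nonempty $B\subseteq W$. Let $y^*$ be $y$ without its root edges. Then $\overline{y^*}=y$, as required.
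\end{proof}

\section{Subquadratic Implementation}\label{sec:impl}

Let $D=\lceil\Lambda^22^{L^2}/\epsilon\rceil$ and $\xi=1/D$. We write $W_j$ and $\Psi_j$ for the terminals and the objective of level $j$. The algorithm is as follows.

\begin{tcolorbox}[colback=white,title=Overview of the algorithm]
\begin{enumerate}
\item Sample $S$, solve the explicit part of Lemma~\ref{lem:root}, and pass to the rooted instance.
\item Set up local access to the levels, cells and terminals.
\item For each level $j\ge1$, build local access to a near-minimizer $y^j$ of $\Psi_j$.
\item Estimate $\sum_j\Psi_j(y^j)$ by sampling, and add the value from the first step.
\end{enumerate}
\end{tcolorbox}

\begin{lemma}\label{lem:impl}
There is a constant $c^*=2^{2^{O(L^2)}}$, independent of $a$, with the following property. If $a\le1/(c^*+4)$, then for each level $j\ge1$, in $\Ot(n^2/\Delta)$ time and with high probability, we obtain a vector $y^j$ in the forest polytope of $W_j$ such that
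\[
\Psi_j(y^j)\le\HK'_j+O\big(r_j(\xi|W_j|+n/\Delta)\big).
\]
Each terminal lies on $\Oe(1)$ edges of $y^j$. The list of these edges and their weights, the cell of a point, and the cost $c_A(\bar y^j_A)$ of a cell are $c^*$-local.
\end{lemma}

We first deduce the main theorem.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $a=1/(c^*+4)$. Since $|W_j|=2\Lambda|Q_j|$, Lemma~\ref{lem:cells} and the choice of $D$ give $\E[\xi\sum_jr_j|W_j|]=O(\epsilon M)$. Also $\sum_jr_jn/\Delta=o(M)$. Apply Markov's inequality to this error and to the nonnegative errors in Lemmas~\ref{lem:root}, \ref{lem:levels} and~\ref{lem:cells}. By Lemmas~\ref{lem:convex} and~\ref{lem:impl}, with probability at least $0.9$, the explicit value plus $\sum_j\Psi_j(y^j)$ is within $O(\epsilon M)$ of the Held--Karp bound of the input.

Assign to the first point of each cell $A$ the cost $c_A(\bar y^j_A)$ and half the cost of the crossing edges at $A$. The amounts add up to $\sum_j\Psi_j(y^j)$. Each point receives $\Oe(r_J\Delta)=\Oe(\Delta^{3/2})$ over all levels. By Hoeffding's inequality, $\Ot(\Delta^3)$ uniformly random points suffice to estimate the sum within $\epsilon n$. The total time is
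\[
\Ot\big(n^2/\sqrt\Delta+n\Delta^{c^*+3}\big)=O(n^{2-a/3}).
\]
We abort if this budget is exceeded.
\end{proof}

\subsection{Access to the Decomposition}

\begin{claim}\label{clm:access}
The nets can be chosen so that membership in $X_j$, the value $h_j(v)$, and the list of points and ports in the cell of $v$ are $O(1)$-local.
\end{claim}

\begin{proof}
The home ball of a point is found in $O(n)$ time. Let $N_j$ consist of $\rho$ and a maximal independent set of the graph on $\{v:h(v)>r_j\}$ that joins points at distance at most $r_j$. This is an $r_j$-net. The neighbors of a vertex lie in its home ball, so membership in $N_j$ is $O(1)$-local by Fact~\ref{fact:mis}.

Since $\rho$ is a net point and is heavy, both $\pi_j(v)$ and the nearest heavy point to $v$ are found in the home ball of $v$ or at $\rho$; we prefer $\rho$ in ties. To test whether a point $u$ is heavy, either $h(u)\le\ell_j$ or we count net points in its home ball. This gives $h_j$, $g_j$, and membership in $U_j$ and $P_j$. Membership of $v$ in $X_j$ follows from these tests on $v$ at levels $0,\dots,j$. Finally, the possible centers and the cell of a light point lie in its home ball. After the nets, these procedures are nested an absolute constant number of times.
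\end{proof}

\subsection{Matchings with Expensive Vertices}

\begin{lemma}\label{lem:matching}
Let $G$ be a graph on a known set $U$ of $\Oe(n)$ vertices, with constant-time adjacency tests. Let $H$ be a graph on a subset of $U$, the \emph{valid} vertices. Suppose each valid vertex lies in $\Oe(1)$ \emph{exceptional} pairs of valid vertices on which $H$ and $G$ disagree. Suppose also that validity and the list of exceptional pairs at a vertex are $c$-local, where $\Delta^{c+2}\le n$. Then in $\Ot(n^2/\Delta)$ time we obtain, with high probability, a matching of $H$ of size at least $\mu(H)/74-n/\Delta$ whose partner function is $O(c+1)$-local.
\end{lemma}

\begin{proof}
Let $b=\Delta^{c+1}$ and $k=\lceil\log_2|U|\rceil$. We assign values to the edges of $G$ in phases $i=0,\dots,k$. All vertices of $U$ are initially active. In phase $i$, every edge with two active ends gains $2^{i-k}/b$. The \emph{load} of a vertex, valid or not, is the total value of its edges to valid vertices.

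In each phase, sample a fresh subset of $U$ at rate $\log^4n/b$. Test the validity of the sampled vertices and read all their adjacencies. This gives an unbiased estimate of the increase in every load. After the phase, freeze each vertex whose estimated load has reached $1$. The total time is $\Ot((n/b)\cdot n\Delta^c)=\Ot(n^2/\Delta)$.

We claim that all estimated loads stay within $0.1$ of the truth. A load increases by at most $1$ in phase $0$, and later by at most twice its previous increase. By induction an active vertex has load at most $1.1$, so its next increase is at most $2.2$. One sampled neighbor contributes at most $1/\log^4n$ to the estimate. By Chernoff's bound, the error in the phase is at most $0.1/(k+1)$ with high probability, which proves the claim. At the end all loads are at most $3.3$, and frozen vertices have load at least $0.9$.

The final value $x_e<2/b$ of an edge is determined by the freezing times of its ends. Form $G'$ by keeping each edge independently with probability $\min\{1,bx_e\}\ge bx_e/2$. Edges between unfrozen vertices are always kept. With high probability, every vertex has at most $5b$ valid neighbors in $G'$, and every frozen vertex has at least $0.4b$.

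Let $H'$ be $H$ without the edges of $G$ that were not kept, and let $F$ be the set of frozen valid vertices. All degrees in $H'$ are at most $6b-1$, and those of $F$ are at least $b/3$. By Vizing's theorem, $\mu(H')\ge|F|/36$. Also $\mu(H')\ge\mu(H)-|F|$. Hence $\mu(H')\ge\mu(H)/37$.

The $G'$-degrees of the valid vertices sum to at most $5b|U|$. Delete from $H'$ every vertex whose $G'$-degree exceeds $5b|U|\Delta/n=\Oe(b\Delta)$. This removes at most $n/\Delta$ vertices. To list the neighbors of a vertex in the remaining graph, scan its adjacencies in $G'$ and its exceptional pairs, and test each of the $\Oe(b\Delta)$ candidates for validity and deletion. Fact~\ref{fact:mis} now gives an $O(c+1)$-local maximal matching of this graph. Its size is at least $\mu(H)/74-n/\Delta$.
\end{proof}

\subsection{Frank--Wolfe Steps}

Fix a level, drop it from $W_j$ and $\Psi_j$, and measure lengths in units of $r_j$. Then $h_j\le1$ and $d_j\le2$. We use the vector $y^*$ of Lemma~\ref{lem:convex} only in the analysis.

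\paragraph{Smoothing.}
Let $s_A(y)$ list the entries of $y$ inside $W_A$ and the degrees of the terminals in $W_A$. It has at most $2\Lambda^2|W_A|$ coordinates. We can write $c_A(\bar y_A)=\Psi_A(s_A(y))$, where $\Psi_A$ applies $c_A$ to the positive parts of the edge coordinates and of two minus the degree coordinates. This function is convex on the whole space. Its subgradients have edge coordinates in $[0,2]$, and their degree coordinate at $w$ is in $[-h_j(w),0]$.

Let $\lambda=\xi/\Lambda^2$, and replace each $\Psi_A$ by its Moreau envelope
\[
\widetilde\Psi_A(s)=\min_{s'}\big\{\Psi_A(s')+\|s-s'\|^2/(2\lambda)\big\}.
\]
The gradient of the envelope is $1/\lambda$-Lipschitz, and is a subgradient of $\Psi_A$ at the minimizer $s'$. The envelope lies below $\Psi_A$ by at most $2\lambda$ times the number of coordinates. The resulting objective $\widetilde\Psi$ therefore satisfies
\begin{equation}\label{eq:smooth}
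\Psi-4\xi|W|\le\widetilde\Psi\le\Psi.
\end{equation}
The constraints \eqref{eq:cell} amount to one flow problem for each subset of $W_A$ and one for each point of $A$. So $c_A$ and $\nabla\widetilde\Psi_A$ are given by a linear and a convex quadratic program of size $\Oe(\Delta^{O(1)})$. Both can be solved exactly in polynomial time~\cite{KTK}.

\begin{claim}\label{clm:forest}
Given local access to $y$, we can use $2D^3$ successive applications of Lemma~\ref{lem:matching} to obtain local access to a forest $F$ on $W$ of maximum degree at most $D$ such that
\[
\nabla\widetilde\Psi(y)\cdot(\mathbf 1_F-y^*)\le O(\xi|W|+n/\Delta).
\]
\end{claim}

\begin{proof}
Let $p_w\in[0,h_j(w)]$ be the negative of the degree coordinate of the gradient at $w$, rounded down to a multiple of $\xi$. Define the \emph{gain} of a pair $uv$ as $b_{uv}=p_u+p_v-q_{uv}\le2$. Here $q_{uv}$ is $d_j(u,v)$ for a crossing pair, and the edge coordinate of $\nabla\widetilde\Psi_A$ for a pair inside $W_A$. The gains are within $2\xi$ of the entries of $-\nabla\widetilde\Psi(y)$. Both $F$ and $y^*$ have total weight at most $|W|$, so it suffices to prove $b(F)\ge b\cdot y^*-O(\xi|W|+n/\Delta)$.

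\emph{Construction.} Start with $F=\emptyset$ and run stages $i=2D,\dots,1$. Let $E_i$ be the set of pairs of gain at least $i\xi$. A component of $F$ is \emph{small} if it has fewer than $D$ vertices. A pair of $E_i$ is \emph{usable} if both ends have degree less than $D$ and they lie in different components, at least one of them small. Each stage has $D^2$ rounds. In a round, find a matching of usable pairs by Lemma~\ref{lem:matching}. Each small component selects the first matching edge that touches it, in a fixed order of all pairs, and the selected edges join $F$.

Degrees stay at most $D$. No cycle is created: on a cycle of components each would select exactly one edge of the cycle, and none would select the last one in the order. At least a $1/(2D)$ fraction of the matching is selected.

\emph{Access.} The \emph{color} of a terminal $w$ records $p_w$, whether its component is small, and whether its degree is less than $D$. Let $U$ consist of all triples of a point, a copy number and a color. A triple is valid if it describes a terminal with its true color. A crossing pair of positive gain has $d_j(u,v)<h_j(u)+h_j(v)$, and hence $d_j(u,v)=d(u,v)$. So usability is determined by the two colors and $d(u,v)$, except for pairs in the same cell or the same small component. This defines $G$, with $\Oe(1)$ exceptional pairs at each terminal. Colors, exceptions and the updated adjacency lists of $F$ each take $\Oe(1)$ calls to the earlier procedures and $\Oe(1)$ computations inside cells.

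\emph{Gain.} Let $F_i$ be the forest after stage $i$. The set of usable pairs only shrinks during a stage. Suppose that at the end it had a matching larger than $148(\xi|W|+n/\Delta)$. Then every round would have added at least $\xi^2|W|$ edges, giving $|W|$ edges in total, which is impossible. So the usable pairs have a vertex cover of size $O(\xi|W|+n/\Delta)$. Also, at most $2\xi|W|$ vertices have degree $D$. Since $y^*$ has degrees at most $2$, its weight at all these vertices is $O(\xi|W|+n/\Delta)$.

Every other pair of $E_i$ lies inside a small component or inside the union $Z$ of the large ones. In a small component $C$ we have $y^*[C]\le|C|-1$, the number of edges of $F_i$ there. In $Z$ we have $y^*[Z]\le|Z|$, while $F_i$ has at least $(1-\xi)|Z|$ edges there. Thus
\[
y^*(E_i)\le|F_i|+O(\xi|W|+n/\Delta).
\]
Finally, $b(F)\ge\xi\sum_i|F_i|$ and $b\cdot y^*\le\xi\sum_iy^*(E_i)+\xi|W|$. There are $2/\xi$ stages, so the claim follows.
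\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:impl}]
Let $\eta=\lambda\xi^3$. Start from $y=0$ and repeat $1/(\eta\xi)=\Lambda^2D^5$ times the update $y\leftarrow(1-\eta)y+\eta\mathbf 1_F$, with $F$ from Claim~\ref{clm:forest}. The vector $y$ stays in the forest polytope, has degrees at most $D$, and has $\Oe(1)$ edges at each terminal. In particular,
\[
\sum_A\|s_A(\mathbf 1_F)-s_A(y)\|^2\le(D^2+2)|W|\le2D^2|W|.
\]
Let $\mathrm{gap}=\widetilde\Psi(y)-\widetilde\Psi(y^*)$. By smoothness, convexity and Claim~\ref{clm:forest}, after an update it is at most
\[
(1-\eta)\,\mathrm{gap}+\eta\cdot O(\xi|W|+n/\Delta)+\eta^2D^2|W|/\lambda,
\]
and the last term equals $\eta\xi|W|$. Initially the gap is $O(|W|)$, because $\Psi(0)\le\Phi(0)+2|W|\le\Psi(y^*)+2|W|$. At the end it is therefore $O(\xi|W|+n/\Delta)$. Together with \eqref{eq:smooth}, this gives the stated bound.

We apply Lemma~\ref{lem:matching} a total of $2\Lambda^2D^8=2^{O(L^2)}$ times. The locality exponent starts at $O(1)$ by Claim~\ref{clm:access}, and each application multiplies it by an absolute constant. This gives the bound on $c^*$.
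\end{proof}

\section{Lower Bounds}\label{sec:lower}

We first prove Theorem~\ref{thm:lower}. The notation of this section is independent of the earlier ones, and hidden constants may depend on $\delta$ except where stated.

\subsection{The Hard Distributions}

Fix a small constant $\kappa>0$, and let
\[
s=\lceil\kappa^{-2}\rceil,\qquad N=\lceil n/s\rceil,\qquad k=N^{1/4},\qquad p=k/N.
\]
Each of the $n$ points joins one of $N$ \emph{groups} uniformly and independently. We denote this assignment by $\Pi$. Each group independently receives a type $\tA$, $\tB$ or $\tC$ according to $\nu=(\frac{1-\kappa}2,\frac{1-\kappa}2,\kappa)$. Define functions of the types by $\psi=(1,-1,0)$ and $\chi=(1,0,-\frac{1-\kappa}{2\kappa})$, both of mean zero, and put
\[
w_0(\sigma,\sigma')=1-\psi(\sigma)\psi(\sigma'),\qquad
w_1(\sigma,\sigma')=w_0(\sigma,\sigma')+\frac{10}{\kappa^2k}\chi(\sigma)\chi(\sigma').
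\]
For large $n$ these values lie in $[0,2]$. In the distribution $\mc D_b$, where $b\in\{0,1\}$, two groups of types $\sigma$ and $\sigma'$ are independently \emph{adjacent} with probability $p\,w_b(\sigma,\sigma')$.

Points of adjacent groups are at distance $1$. Points of the same group of type $\tB$ are at distance $1/n$. All other distances are $2$. This is a metric, since points of one group have the same distances to all points outside it.

\begin{claim}\label{clm:gap}
Under $\mc D_0$, $\TSP\ge(1-2\kappa)n$ with probability $1-o(1)$. Under $\mc D_1$, $\TSP\le(1/2+O(\kappa))n$ with probability at least $0.98$, where the hidden constant is absolute.
\end{claim}

\begin{proof}
With high probability, $(1-\kappa+o(1))n/2$ points have type $\tA$. Under $\mc D_0$ they are pairwise at distance $2$, which gives the first bound.

Under $\mc D_1$, groups of type $\tA$ are adjacent with probability $10/(\kappa^2N)$. By a union bound, with high probability every $\lceil\kappa N\rceil$ of them span an edge. A maximal matching among them, chosen independently of $\Pi$, then leaves at most $\kappa N$ unmatched. Visit each matched pair of groups by alternating between them for as long as possible. If their sizes are $n_1$ and $n_2$, this costs at most $n_1+n_2+1+|n_1-n_2|$, and $\E|n_1-n_2|\le\sqrt{2s}$. Visit each group of type $\tB$ consecutively, at total cost at most $2N+1$. Pay $2$ for every other point. Beyond one unit for each point of type $\tA$, the expected cost is $O(\kappa n+N\sqrt s)=O(\kappa n)$. Markov's inequality finishes the proof.
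\end{proof}

We strengthen the oracle. It reports whether two points lie in adjacent groups, in distinct nonadjacent groups, or in the same group. In the last case it also reports whether the group has type $\tB$. The \emph{transcript} is the sequence of answers.

\begin{lemma}\label{lem:tv}
For a deterministic algorithm with $Q=o(n^{9/8})$ queries, the transcripts under $\mc D_0$ and $\mc D_1$ have total variation distance $o(1)$.
\end{lemma}

For $\kappa$ small enough in terms of $\delta$, Claim~\ref{clm:gap} shows that a $(2-\delta)$-approximation distinguishes the two distributions with constant advantage. Fixing the random bits of the algorithm, we see that Lemma~\ref{lem:tv} implies Theorem~\ref{thm:lower}.

\subsection{Good Transcripts}

Assume $Q\ge n$ and let $m=100Qp$. Then $pm^2=o(1)$, $Qp^2=o(1)$ and $Q\sqrt k/N=o(k)$. Choose $q=o(k)$ with $Q\sqrt k/N=o(q)$.

A query is \emph{positive} if its points lie in the same group or in adjacent groups. A point becomes \emph{exposed} when it takes part in a positive query. It is also exposed, \emph{by force}, once it has taken part in $\lfloor N/(6k)\rfloor$ queries. A group is exposed if it contains an exposed point, and \emph{tested} if two of its points were queried against each other. Let $\Gamma$ be the graph of the pairs of groups found to be adjacent. An assignment $\Pi$ and a transcript $\tau$ form a \emph{good} pair if:
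\begin{enumerate}
\item at most $m$ points are exposed;
\item $\Gamma$ is a forest; and
\item there is a set of at most $q$ \emph{hot} groups such that every tested group is hot or has a hot neighbor in $\Gamma$.
\end{enumerate}

\begin{claim}\label{clm:good}
Under $\mc D_0$, the pair $(\Pi,\tau)$ is good with probability $1-o(1)$.
\end{claim}

\begin{proof}
With high probability every group has at most $3k-1$ neighbors. Condition on the types and such a graph. Consider a point whose queries so far are all negative and number at most $N/(6k)$. Given the transcript and the groups of all other points,
\begin{equation}\label{eq:uniform}
\text{its group is uniform over a set of at least $N/2$ groups.}
\end{equation}
So a query that involves an unexposed point is positive with probability at most $6p$. At most $13Qp$ points are exposed by force. The first condition thus holds with high probability, and below we stop the process if it fails.

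Now fix $\Pi$ and the types, and use the randomness of the graph. The first query to a pair of groups finds an edge with probability at most $2p$. There are at most $m^2$ pairs of exposed groups. So with probability $1-o(1)$, no new edge of $\Gamma$ is ever found between two groups that are already exposed. This implies the second condition.

A tested group $g$ has two exposed points. Consider the step at which it first has two, and let $v\in g$ be a point exposed in this step. We use \eqref{eq:uniform} in each of the following cases.
\begin{itemize}
\item The point $v$ is exposed by force into an exposed group. The probability that this ever happens is at most $m\cdot2m/N=o(1)$.
\item The point $v$ is queried against a point of $g$. Declare $g$ hot. This has probability at most $2/N$ per query.
\item The group $g$ is already exposed, and $v$ is queried against an unexposed point of an adjacent group. The probability that this ever happens is $O(Q\cdot(m/N)\cdot p)=o(1)$.
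\item The group $g$ is already exposed, and $v$ is queried against an exposed point of an adjacent group $g'$. By the previous paragraph, $gg'$ is already in $\Gamma$. Declare $g'$ hot. While $g'$ has degree at most $\sqrt k$ in $\Gamma$, this has probability at most $2\sqrt k/N$ per query. At most $2m/\sqrt k$ groups reach a larger degree in the forest $\Gamma$.
\end{itemize}
Outside events of probability $o(1)$, the expected number of hot groups is $O(Q\sqrt k/N)=o(q)$. Markov's inequality gives the third condition.
\end{proof}

\subsection{Comparing the Likelihoods}

\begin{proof}[Proof of Lemma~\ref{lem:tv}]
By Claim~\ref{clm:good}, it suffices to show that $\Pr_1[\tau\mid\Pi]\ge(1-o(1))\Pr_0[\tau\mid\Pi]$ uniformly over good pairs that can occur under $\mc D_0$. Let $\Gamma^-$ be the set of pairs of groups found to be nonadjacent. Let $\mathbf 1_\tau$ indicate that the types of the tested groups agree with the answers. Taking the expectation over the types,
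\[
\Pr\nolimits_b[\tau\mid\Pi]=p^{|E(\Gamma)|}\ \E\Big[\mathbf 1_\tau\prod_{e\in E(\Gamma)}w_b(e)\prod_{e\in\Gamma^-}(1-pw_b(e))\Big].
\]

\emph{Non-edges.} Fix the types of the exposed groups, which determines everything but the last product. Since $Qp^2=o(1)$, that product equals $(1+o(1))e^{-p|\Gamma^-|}e^{Y_b}$, where $Y_b=p\sum_{e\in\Gamma^-}(1-w_b(e))$. A term with an unexposed end has mean zero. Hence $|\E Y_1|=O(pm^2)$, and $\E e^{Y_1}\ge1-o(1)$ by Jensen's inequality.

The variable $Y_0$ is a polynomial in the independent values of $\psi$ on the unexposed groups. Its constant term is $O(pm^2)$. The squares of its linear coefficients sum to at most $p^2mQ=o(1)$. Its quadratic part $Y'$ has no diagonal terms, and its coefficient matrix has Frobenius norm $\zeta=O(p\sqrt Q)=o(1)$. The Hanson--Wright inequality~\cite{RV} gives $\Pr[|Y'|>t]\le2\exp(-\Omega(\min\{t^2/\zeta^2,t/\zeta\}))$, so $\E e^{2Y'}\le1+o(1)$. By Hoeffding's lemma the same holds for the linear part. Cauchy--Schwarz then gives $\E e^{Y_0}\le1+o(1)$. It remains to prove $Z_1\ge(1-o(1))Z_0$, where
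\[
Z_b=\E\Big[\mathbf 1_\tau\prod_{e\in E(\Gamma)}w_b(e)\Big].
\]

\emph{Edges.} Let $\Gamma'$ consist of the hot groups and all paths of $\Gamma$ between them. Average out the groups outside $\Gamma'$, leaves first. An untested leaf contributes $1$, because every row of $w_b$ has mean $1$ under $\nu$. A tested group outside $\Gamma'$ is attached directly to a hot group. It contributes a function of the type of that group, and this function does not depend on $b$, because $\chi$ has mean zero on each of $\{\tB\}$ and $\{\tA,\tC\}$.

All leaves of $\Gamma'$ are hot. Cutting $\Gamma'$ at hot groups, their neighbors and branch points therefore leaves at most $6q$ paths, whose interior groups carry no further factors. Let $P_b(\sigma,\sigma')=w_b(\sigma,\sigma')\nu(\sigma')$, a stochastic matrix. Averaging out the interior of a path with $t$ edges gives $P_b^t(\sigma,\sigma')/\nu(\sigma')$. We claim that, entrywise and uniformly in $t\ge1$,
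\begin{equation}\label{eq:kernel}
P_1^t\ge(1-O(1/k))P_0^t.
\end{equation}
For $t=1$ this holds because the nonzero values of $w_0$ are at least $1$. For $t\ge2$, note that $P_0(\sigma,\tC)=\kappa$ for all $\sigma$, and $P_0(\tC,\cdot)=\nu$. So $P_0^t(\sigma,\sigma')\ge\kappa\nu(\sigma')$, and $P_0$ contracts row vectors of sum zero by a factor $1-\kappa$ in the $\ell_1$ norm. The rows of $P_1-P_0$ have sum zero and norm $O(1/k)$. Hence all entries of
\[
P_1^t-P_0^t=\sum_{i<t}P_1^{t-1-i}(P_1-P_0)P_0^i
\]
are $O(1/k)$, which proves \eqref{eq:kernel}. We conclude that $Z_1\ge(1-O(1/k))^{6q}Z_0=(1-o(1))Z_0$.
\end{proof}

\subsection{The Exponent for the Held--Karp Bound}

\begin{proof}[Proof of Theorem~\ref{thm:hk-lower}]
By \cite[Theorem~1]{ABRR}, whose hard instances are bipartite, for every $\gamma>0$ there is an $\epsilon'>0$ such that estimating the maximum matching size $\mu$ of an $n$-vertex bipartite graph within $\epsilon'n$ requires $\Omega(n^{2-\gamma})$ adjacency-matrix queries.

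Replace each vertex by $t$ copies. Put copies of adjacent vertices at distance $1$, and all other pairs at distance $2$. An optimal solution of \eqref{eq:hk} with all degrees $2$ has total weight $tn$. By K\"onig's theorem, the pairs at distance $1$ are covered by $t\mu$ points, so they carry weight at most $2t\mu$. On the other hand, each matching edge provides a path with $2t-1$ unit edges, and these paths extend to a tour. Thus
\[
2t(n-\mu)\le\HK\le2t(n-\mu)+\mu.
\]
For $\epsilon=\epsilon'/2$ and $t=\lceil1/\epsilon\rceil$, a $(1+\epsilon)$-approximation of $\HK$ determines $\mu$ within $\epsilon'n$.
\end{proof}

\section*{AI Disclosure}

The results and the text of this paper were produced by an AI model. The proofs have not been formally verified or independently refereed.

\end{document}
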